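\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\nr}{|\cdot|}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cost}{cost}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[High-dimensional cohomology over number rings]{On the high-dimensional cohomology of special linear groups over number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the number rings $\OO$ for which the rational cohomology of $\SL_n(\OO)$ vanishes, for large $n$, in each fixed codimension $i$ below the virtual cohomological dimension. They are the principal ideal domains other than three imaginary quadratic ones. When the unit group is infinite, vanishing holds for $n\ge 3i+2$, and this uniform range is optimal.
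\end{abstract}

\maketitle

\section{Introduction}
Let $\OO$ be the ring of integers of a number field $F$ with $r_1$ real and $r_2$ complex places. We prove the following vanishing theorem (where $u=r_1+r_2-1$ is the rank of $\OO^\times$ and
$\nu_n=r_1\binom{n+1}{2}+r_2n^2-n-u$ is the virtual cohomological dimension of $\SL_n(\OO)$ \cite{BS}).

\begin{theorem}\label{ONE}
Suppose that $F\ne\QQ$ has class number one. Then $$H^{\nu_n-i}(\SL_n(\OO),\QQ)=0$$ in each of the following cases.
\begin{enumerate}
\item[(i)] $u\ge1$ and $n\ge 3i+2$.
\item[(ii)] $F$ has discriminant $-3,-4,-7,-8,-11$ or $-19$, and $n\ge 5i+2$.
\item[(iii)] $F$ has a real place and narrow class number one, $u\ge3$, and $n\ge i+2$.
\end{enumerate}
\end{theorem}

For $\OO=\ZZ$, vanishing when $n\ge i+2$ was conjectured by Church, Farb and Putman \cite{CFP14}. After the cases $i\le2$ \cite{LS,CP,BMPSW}, the conjecture was recently proved by Deng \cite{Deng}. Much less was known for other rings. Codimension $0$ was settled for Euclidean rings by Lee and Szczarba \cite{LS}, and for principal ideal domains with a real place in \cite{CFP19}. Codimension $1$ was settled for the Gaussian and Eisenstein integers in \cite{KMPW}. The question for general number rings is discussed in \cite{Rog}, where non-zero classes are produced along lines of slope $1/2$ and $1/3$. We know of no earlier eventual vanishing result with $F\neq\QQ$ and $i\ge2$. Together with Deng's theorem and known non-vanishing results, Theorem \ref{ONE} answers the question for every number ring.

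\begin{theorem}\label{TWO}
The following are equivalent for a number field $F$.
\begin{enumerate}
\item[(i)] For each $i\ge0$ one has $H^{\nu_n-i}(\SL_n(\OO),\QQ)=0$ for all large $n$.
\item[(ii)] $F$ has class number one and is not $\QQ(\sqrt{-43})$, $\QQ(\sqrt{-67})$ or $\QQ(\sqrt{-163})$.
\end{enumerate}
\end{theorem}

Our argument resembles in outline the scheme by which Dutour Sikiri\'c, Ellis and Sch\"urmann \cite{DES} computed the homology of $\PSL_4(\ZZ)$. One breaks a large complex into pieces induced from stabilizers, replaces each piece by a small model, and reassembles the models by Wall's perturbation lemma. Their pieces are Voronoi cells, which cannot be listed for all $n$. Ours are induced from the stabilizers of simplices of the Tits building, that is, from parabolic subgroups.

There are four steps. Section \ref{sectwo} extracts the pieces from Franke's filtration of the space of automorphic forms, and Section \ref{secthree} bounds their homology. These bounds alone are too weak, because some pieces have homology above the virtual cohomological dimension. The next step, in Section \ref{secfour}, identifies the first perturbation term for a chain of Hecke characters as a bar differential, and this removes the unwanted classes. The last step, in Sections \ref{secfive} and \ref{secsix}, shows that this cancellation survives wherever it is needed and then counts degrees.

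(The closest earlier argument is that of \cite{Deng}, which also uses Franke's theory, groups the inducing data by means of constant terms, and counts Harish-Chandra parameters. It relies on lower bounds for the weights of level one cusp forms over $\QQ$. Such bounds fail over general fields, and non-parallel Hecke characters and units appear. We use instead the interaction between the different embeddings of $F$. The bar complex of Section \ref{secfour} is a form of Franke's complex of compact duals \cite{Fr2}.)

The range in Theorem \ref{ONE}(i) cannot be improved, even for Euclidean rings. We make no such claim for (ii).

\begin{proposition}\label{THREE}
For $F=\QQ(\sqrt{29})$ and $n=3i+1$ one has $H^{\nu_n-i}(\SL_n(\OO),\QQ)\neq0$.
\end{proposition}

As noted above, classes of slope $1/3$ first appeared in \cite{Rog}. Proposition \ref{THREE} and Theorem \ref{TWO} are proved in the final section. Until the proof of Theorem \ref{TWO} we assume that $F\ne\QQ$ has class number one.

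\section{Automorphic forms and a filtration by induced modules}\label{sectwo}

Let $G_n=\GL_n(F\otimes\RR)$, with Lie algebra $\fg_n$ and standard maximal compact subgroup $K_n$. A \emph{module} is a $(\fg_n,K_n)$-module, and $H_*(M)$ is its relative Lie algebra homology. We write $N_1\times\dots\times N_t$ for normalized induction from a block upper triangular subgroup. The group $K_n$ acts on the top exterior power of $\fg_n/\mathfrak k_n$ by a sign character $o$, which factors through $\det$. The idelic norm is denoted by $\nr$.

Fix a character $\psi$ of $\widehat\OO^\times$. All automorphic forms below transform under $\GL_n(\widehat\OO)$ by $\psi\circ\det$. Twisting by a Hecke character makes them everywhere unramified, so the finite places contribute only scalars to induced representations and intertwining operators. Polynomials in $\log|\det|$ are allowed as factors. Let $\cA_n$ be the module of automorphic forms on $\GL_n(F)\backslash\GL_n(\Ad)$ whose generalized infinitesimal character is that of the trivial representation.

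\begin{lemma}\label{reduce}
The following are equivalent:
\begin{enumerate}
\item[(i)] $H^q(\SL_n(\OO),\QQ)=0$ for all $q\ge\nu_n-i$;
\item[(ii)] $H_k(\cA_n\otimes o)=0$ for all $k\le n+i$ and all $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class number is one, so $\GL_n(\Ad)=\GL_n(F)\,G_n\,\GL_n(\widehat\OO)$. Franke's theorem \cite[Theorem 18]{Fr} says that automorphic forms compute group cohomology. With Poincar\'e duality for $(\fg_n,K_n)$, and since $\dim G_n/K_n=\nu_n+u+n$, it gives
$$H^q(\GL_n(\OO),\psi^{-1}\circ\det)\cong H_{\nu_n+u+n-q}(\cA_n\otimes o).$$
The group $\OO^\times=\GL_n(\OO)/\SL_n(\OO)$ acts on $H^*(\SL_n(\OO),\CC)$ through a finite quotient, because $n$th powers act trivially. Every character of finite order of $\OO^\times$ extends to $\widehat\OO^\times$ \cite{Ch}. The Hochschild--Serre spectral sequence now shows that the top degree of the cohomology on the left, as $\psi$ varies, exceeds the top degree for $\SL_n(\OO)$ by exactly $u$.
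\end{proof}

We have $\cA_n=\bigoplus_\Phi\cA(\Phi)$, where $\Phi$ runs over cuspidal supports \cite{MW95,FS}. Thus $\Phi$ is a collection of cuspidal representations $\pi$ of groups $\GL_d(\Ad)$, not necessarily unitary. We call them \emph{blocks}, and $d$ is the \emph{rank} of $\pi$. A block of rank one is a \emph{character}.

At an embedding $\tau\colon F\to\CC$, the infinitesimal character of $\pi$ is a set $S_\tau(\pi)$ of $d$ numbers. For each $\tau$ these sets partition $\{\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\}$. In particular the blocks are distinct. The \emph{centre} $c(\pi)$ is the real number for which $\pi\nr^{-c(\pi)}$ is unitary. Unitarity gives
\begin{equation}\label{pure}
S_{\bar\tau}(\pi)=2c(\pi)-S_\tau(\pi).
\end{equation}
Twisting by $\nr$ adds $1$ to $c(\pi)$ and to each $S_\tau(\pi)$. The definitions and results of the rest of this section apply to subsets of $\Phi$ as well.

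A \emph{bond} is a pair $\{\pi,\pi\nr^{-1}\}\subset\Phi$, with \emph{upper end} $\pi$. A set $B$ of bonds divides $\Phi$ into connected pieces, called its \emph{segments}. The segments of the set of all bonds are called \emph{chains}. The \emph{length} of a segment $T$ is its number of blocks, its centre $c(T)$ is the mean of their centres, and $S_\tau(T)$ is the union of their sets $S_\tau$. Then \eqref{pure} holds for $T$.

By \cite{MW89}, segments parametrize the discrete spectrum up to twist, with multiplicity one. Let $[T]$ be the representation attached to $T$, tensored with $\CC[\log|\det|]$. For a segment of characters this representation is one-dimensional.

A \emph{word} is an ordering $w=(\pi_1,\dots,\pi_k)$ of $\Phi$. The corresponding cuspidal component of the constant term is a module map
$$c_w\colon\cA(\Phi)\to[\pi_1]\times\dots\times[\pi_k],$$
and these maps are jointly injective. A word \emph{respects} a bond if the lower end precedes the upper end. On $[T]$ the only non-zero $c_w$ is the one respecting all bonds of $T$. For a set $A$ of bonds, define a submodule
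$$\cA(\Phi;A)=\{f: c_wf=0\text{ whenever $w$ fails to respect some bond of }A\}.$$

For each set $B$ of bonds, choose an ordering $T_1,\dots,T_r$ of its segments with non-increasing centres, and put $M_B=[T_1]\times\dots\times[T_r]$. Let $w_B$ list $T_1,\dots,T_r$ in turn, each in order of increasing centre. Then $w_B$ respects exactly the bonds of $B$, and $M_B$ embeds naturally in the target of $c_{w_B}$.

\begin{proposition}\label{franke}
There are linear maps $E_B\colon M_B\to\cA(\Phi)$ such that:
\begin{enumerate}
\item[(i)] $\bigoplus_BE_B$ is bijective;
\item[(ii)] $c_wE_B=0$ unless $w$ respects every bond of $B$, and $c_{w_B}E_B$ is the natural embedding;
\item[(iii)] $\cA(\Phi;A)=\bigoplus_{B\supset A}E_B(M_B)$ for every $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
An element of $M_B$ is a sum of derivatives $\partial\varphi_\lambda|_{\lambda=\lambda_0}$. Here $\varphi_\lambda$ is a flat section of the family induced from the unramified twists of the discrete representations attached to the $T_j$, and $\lambda_0$ is given by the centres. The map $E_B$ sends such a derivative to the \emph{main value} of $\partial E(\varphi,\lambda)$. This is the constant Laurent coefficient at $\lambda_0$, along a generic line, of the differentiated Eisenstein series.

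By \cite[Theorem 14]{Fr}, $\cA(\Phi)$ has a finite filtration whose graded module is identified, by main values, with the colimit of such induced modules over a groupoid. The objects of the groupoid are discrete inducing data with parameter in the closed positive chamber, and its morphisms are Weyl group elements. The isomorphism classes of objects are the sets $B$. There are no non-trivial automorphisms, since the infinitesimal character is regular. This proves (i).

By the constant term formula \cite[II.1.7]{MW95}, the cuspidal components of $E(\varphi,\lambda)$ are indexed by the shuffles of the increasing words of the $T_j$. The trivial shuffle contributes $\varphi_\lambda$. Distinct shuffles give distinct words at $\lambda_0$, and (ii) follows.

The inclusion $\supset$ in (iii) follows from (ii). Conversely let $f=\sum E_Bf_B\in\cA(\Phi;A)$, and let $B$ be minimal with $f_B\ne0$. Then $c_{w_B}f=f_B\ne0$, so $A\subset B$. Every $B$ with $f_B\neq0$ contains such a minimal one.
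\end{proof}

It follows that the submodules $\sum_{|B|\ge p}\cA(\Phi;B)$ filter $\cA(\Phi)$. The graded module is $\bigoplus_BM_B$, and the maps $c_{w_B}$ give the identification. We also need coarser subquotients.

\begin{lemma}\label{coarse}
Let $\Phi=\Phi_1\sqcup\dots\sqcup\Phi_t$, let $A_j$ be a set of bonds of $\Phi_j$, and put $A=\bigcup A_j$. Let $Z$ be the set of bonds joining different parts. Suppose that, for every $B\supset A$ disjoint from $Z$ and all $j<l$, each segment of $B$ in $\Phi_j$ has centre at least that of each segment in $\Phi_l$. Then the constant term induces an isomorphism
$$\cA(\Phi;A)\Big/\sum_{b\in Z}\cA(\Phi;A\cup\{b\})\ \cong\ \cA(\Phi_1;A_1)\times\dots\times\cA(\Phi_t;A_t).$$
\end{lemma}

\begin{proof}
The upper end of a bond $b\in Z$ lies in an earlier part than its lower end. So no concatenation of words of $\Phi_1,\dots,\Phi_t$ respects $b$, and the constant term kills $\cA(\Phi;A\cup\{b\})$.

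Let $B=\bigcup B_j\supset A$ be disjoint from $Z$. The constant term maps $\cA(\Phi;B)$ into $\cA(\Phi_1;B_1)\times\dots\times\cA(\Phi_t;B_t)$, by the definition of these modules. By hypothesis we may choose $w_B=w_{B_1}\cdots w_{B_t}$. Filter both sides by $|B|$. Both graded modules are then identified with $\bigoplus_B M_B$ by the maps $c_{w_B}$, so the graded map is the identity.
\end{proof}

\section{Homology of the induced modules}\label{secthree}

For a module $N$, let $\delta(N)$ be the least $k$ such that $H_k(N\otimes E)\ne0$ for some irreducible finite-dimensional module $E$. For disjoint subsets $\Phi',\Phi''\subset\Phi$ put
$$\inv(\Phi',\Phi'')=\#\{(\tau,a,b): a\in S_\tau(\Phi'),\ b\in S_\tau(\Phi''),\ a<b\}.$$
We call these triples \emph{inversions}.

Let $N_j$ be a subquotient of $\cA(\Phi_j)$, for disjoint $\Phi_1,\dots,\Phi_t$, and let $\ell=\sum_{j<l}\inv(\Phi_j,\Phi_l)$. Let $P$ be the inducing parabolic subgroup, with nilradical $\mathfrak n$ and modulus character $\delta_P$. Shapiro's lemma and Kostant's theorem, in the form dual to \cite[III.3.3]{BW}, give a natural isomorphism
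\begin{equation}\label{shapiro}
H_{k}\big((N_1\times\dots\times N_t)\otimes E\big)\cong\Big(\bigotimes_jH_*(N_j\otimes E_j)\Big)_{k-\ell}.
\end{equation}
Here $E$ has infinitesimal character dual to that of the induced module; otherwise the homology is zero. The module $\bigotimes E_j$ is $\delta_P^{-1/2}$ times the unique constituent of $H_*(\mathfrak n,E)$ with the appropriate infinitesimal character. In particular
\begin{equation}\label{additive}
\delta(N_1\times\dots\times N_t)\ge\ell+\sum_j\delta(N_j).
\end{equation}

When $E=o$, this constituent is generated by the exterior product of the root vectors indexed by the inversions. Suppose that $N_j=[\chi]$ for a character $\chi$ that takes part in no inversion. The $j$th factor of the Levi subgroup then acts on this exterior product trivially, and we obtain:
\begin{equation}\label{sign}
\text{the homology is zero unless $\chi_\infty$ agrees with $o$ on $K_1$.}
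\end{equation}

It remains to treat a single segment. Put
$$b_d=r_1\Big\lfloor\frac{d^2}4\Big\rfloor+r_2\binom d2,\qquad q(d,r)=r\,b_d+[F:\QQ]\binom r2\binom d2 .$$

\begin{lemma}\label{speh}
If $T$ consists of $r$ blocks of rank $d$, then $\delta([T])\ge1+q(d,r)$.
\end{lemma}

\begin{proof}
The factor $\CC[\log|\det|]$ has homology in degree $1$ only. The archimedean components of a block are generic, unitary up to twist, and have regular integral infinitesimal character. They are therefore essentially tempered \cite{Cl}.

By \cite{MW89,Sp}, the component of the discrete representation at a real place is then a twist of a module $A_{\mathfrak q}(\lambda)$ with Levi subgroup $\GL_r(\CC)^{\lfloor d/2\rfloor}$, times $\GL_r(\RR)$ if $d$ is odd. At a complex place the Levi subgroup is $\GL_r(\CC)^d$. The homology of $A_{\mathfrak q}(\lambda)$ vanishes below half the codimension of the symmetric space of the Levi subgroup \cite{VZ}. This number is $r\lfloor d^2/4\rfloor+\binom r2\binom d2$ at a real place and $r^2\binom d2$ at a complex place. Summing over places gives $q(d,r)$.
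\end{proof}

\section{Perturbation theory}\label{secfour}

We use Wall's lemma \cite{Wall}, \cite[Lemma 4]{DES} over a field, where the smallest model of a complex is its homology.

\begin{lemma}\label{wall}
Let $C$ be a chain complex of vector spaces with a finite filtration whose graded pieces are $C^p$. Then $\bigoplus_pH_*(C^p)$ has a differential $d_1+d_2+\cdots$ with homology $H_*(C)$. The term $d_k$ moves $k$ steps down the filtration, and $d_1$ is the connecting homomorphism.
\end{lemma}

\begin{proof}
Split the filtration and write the differential as $d_0+d'$, where $d_0$ preserves each $C^p$. Choose an inclusion $\alpha$, a projection $\beta$ and a homotopy $h$ contracting each $(C^p,d_0)$ onto its homology. The new differential is the finite sum $\sum_{k\ge0}\beta d'(-hd')^k\alpha$.
\end{proof}

Thus $\delta$ of a filtered module is at least the minimum of $\delta$ over its graded pieces. For a chain of characters that minimum is $1$, and the term $d_1$ improves on it considerably.

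\begin{proposition}\label{chain}
If $I$ is a chain of $m$ characters, then $\delta(\cA(I))\ge2m-1$.
\end{proposition}

\begin{proof}
After twisting we may take $\psi=1$ and $I=\{\nr^{(m-1)/2},\dots,\nr^{(1-m)/2}\}$. The only coefficient modules to consider are then the characters $\epsilon=\prod_{v\in J}\sgn\det_v$, for $J$ a set of real places. Let $\fg_a^1\subset\fg_a$ be the kernel of the differential of $\log|\det|$, and put $R_a=H_*(\fg^1_a,K_a;\epsilon)$. Block sum makes $R=\bigoplus_{a\ge1}R_a$ an algebra without unit, commutative up to signs. We call $a$ the rank of an element of $R_a$.

\emph{The algebra $R$.} The dual of $R_a$ consists of invariant forms. For $J=\emptyset$ it is the exterior algebra on the forms $\omega_{2j-1,v}$ of degree $2j-1$, modulo one linear relation in degree $1$. Here $v$ is an infinite place, $1\le j\le a$, and $j$ is odd if $v$ is real. For $J\ne\emptyset$ it is zero if $a$ is odd. If $a$ is even, it is the free module over the same algebra on the product $e_a$ of the Euler forms at the places in $J$, which has degree $a|J|$. Under block sum the forms $\omega$ are additive and $e_a$ is multiplicative.

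Let $\sigma$ be a class of lowest degree in $R_1$ if $J=\emptyset$, and in $R_2$ otherwise. Its degree is $2|J|$. Multiplication by $\sigma$, with values in $R_a$, is transpose to the map that sends each $\omega$ to the form of the same name (or to zero if there is none) and $e_a$ to $\pm e_{a-2}$. This map is onto. For $J=\emptyset$ its kernel lies in degrees $\ge2a-1$. For $J\ne\emptyset$ its kernel lies in degrees $\ge a|J|+2a-3\ge 2a-1$. So multiplication by $\sigma$ is injective, and there is a bigraded splitting $R=\CC\sigma\oplus\sigma R\oplus W$ with
\begin{equation}\label{letters}
\deg y+1\ge2\operatorname{rank}y\quad(y\in W),\qquad \deg\sigma+1\ge2\operatorname{rank}\sigma-1.
\end{equation}

\emph{The term $d_1$.} Filter $\cA(I)$ by $|B|$. There are no inversions. By \eqref{shapiro}, if the segments of $B$ have lengths $a_1,\dots,a_r$, then $H_*(M_B\otimes\epsilon)$ is $R_{a_1}\otimes\dots\otimes R_{a_r}$ shifted up by $r$. We write its elements as $[y_1|\cdots|y_r]$. Since $\cA(I;B)$ is a submodule, $d_1$ has components only from $B$ to sets $B\cup\{b\}$. We claim that each component is a non-zero multiple of the map that multiplies the two letters adjacent to $b$, up to Koszul signs.

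By Lemma \ref{coarse} and the naturality of \eqref{shapiro}, we may assume that $B$ has just two segments, of lengths $a$ and $m-a$. Remove the factor $\CC[\log|\det|]$ common to all the modules. We must compute the connecting map of the extension
$$0\to\CC\to X\to Y\to0$$
given by $\cA(I;B)$. Here $Y$ is induced, without normalization, from $\delta_P\otimes\CC[t]$, where $P$ is the maximal parabolic subgroup of type $(a,m-a)$ and $t=\log\delta_P$. Differentiation in $t$ gives an exact sequence $0\to Y_0\to Y\to Y\to0$.

The Eisenstein series $E(\varphi,s)$ induced from $\delta_P^{1+s}$ has at most a simple pole at $s=0$. Its residue is a fixed non-zero multiple of $\int_{K_m}\varphi$. Define a module map $Y\to X$ by
$$\varphi\,t^k\mapsto\partial_s^k\big(sE(\varphi,s)\big)\big|_{s=0}.$$
On $Y_0$ it is the residue, and its composite with the constant term $X\to Y$ is $d/dt$. So it is a map from the second exact sequence to the first, equal to the identity on the quotients.

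Under Shapiro's lemma the connecting map of the second sequence identifies $H_*(Y\otimes\epsilon)$ with the summand $R_a\otimes R_{m-a}$ of $H_*(Y_0\otimes\epsilon)$. Under the same lemma, integration $Y_0\to\CC$ induces the map given by the inclusion of the Levi subgroup. The composite is the product in $R$, as claimed.

\emph{The homology of $d_1$.} Take all letters from $\CC\sigma$, $\sigma R$ or $W$. The \emph{prefix} of $[y_1|\cdots|y_r]$ is its maximal initial run of letters from $W$, and the \emph{tail} is the rest. Filter by the total rank of the prefix, and then by its number of letters. Since $\CC\sigma\oplus\sigma R$ is an ideal, every product involving a letter of the prefix lowers this filtration, while products within the tail keep the prefix.

A non-empty tail is $[\sigma]$, or $[\sigma|y|z_1|\cdots|z_k]$, or $[\sigma y|z_1|\cdots|z_k]$ with $y\in R$. Filter further by $k$. The only remaining part of $d_1$ sends the second kind of tail isomorphically to the third. So the homology of $d_1$ is, degree by degree, no larger than the span of the elements $[y_1|\cdots|y_p]$ and $[y_1|\cdots|y_p|\sigma]$ with all $y_j\in W$. By \eqref{letters} these have degree at least $2m-1$. Lemma \ref{wall} completes the proof.
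\end{proof}

\section{Crossings of chains}\label{secfive}

For distinct blocks put $x(\pi,\pi')=\min(\inv(\pi,\pi'),\inv(\pi',\pi))$. This is zero exactly when one block lies entirely above the other at every embedding. For distinct chains put $x(C,C')=\sum_{\pi\in C,\pi'\in C'}x(\pi,\pi')$.

As $\pi$ runs through a chain, the $j$th largest elements of the sets $S_\tau(\pi)$ form a run of consecutive values. Of two disjoint runs, one lies entirely above the other. Hence $\inv(\pi,\pi')$ is the same for all $\pi\in C$ and $\pi'\in C'$.

For a chain $I$ of $m$ characters, define the integer
$$k(I)=\frac1m\sum_{C\ne I}x(I,C).$$
We call $I$ \emph{free} if $k(I)=0$, \emph{long} if $m\ge2$, and \emph{thin} if it is long and $k(I)\le1$. A block forming a chain by itself is \emph{lone}. The \emph{hull} of $I$ is the closed interval spanned by the centres of its characters.

\begin{lemma}\label{hull}
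Let $I$ be thin, and let $T$ be a segment of another chain with centre in the hull of $I$. Then $F$ is imaginary quadratic, and $T$ is a lone character $\chi'$ with $\inv(\chi,\chi')=\inv(\chi',\chi)=1$ for $\chi\in I$. There is at most one such $T$.
\end{lemma}

\begin{proof}
Twist a character of $I$ by a real power of $\nr$ so that its centre becomes $c(T)$. Its parameter $a_\tau$ at $\tau$ then lies in the real interval spanned by $S_\tau(I)$, and this interval misses $S_\tau(T)$. By \eqref{pure}, the reflection $a\mapsto2c(T)-a$ sends $a_\tau$ to $a_{\bar\tau}$ and $S_\tau(T)$ to $S_{\bar\tau}(T)$. So $T$ has as many parameters above $I$ at $\tau$ as it has below $I$ at $\bar\tau$.

Let the chain of $T$ consist of $r$ blocks of rank $d$. It follows that $\inv(\chi,\pi)=\inv(\pi,\chi)=d[F:\QQ]/2$ for every block $\pi$ of this chain, and that $d$ is even if $F$ has a real place. The chain contributes $rd[F:\QQ]/2$ to $k(I)\le1$, and all the assertions follow.
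\end{proof}

In the exceptional case of Lemma \ref{hull}, the character $\chi'$ can be moved out of the way. (Intertwining operators in the critical range are used in a similar manner in \cite{HR}.)

\begin{lemma}\label{move}
For $I$ and $\chi'$ as in Lemma \ref{hull}, the constant term is an isomorphism $\cA(I\cup\{\chi'\})\cong[\chi']\times\cA(I)$.
\end{lemma}

\begin{proof}
Let $\chi\in I$. The character $\chi/\chi'$ is unramified, with infinite component $z^p\bar z^q$ for integers $p,q$ with $pq<0$. It is trivial on the unit $-1$, so $p+q$ is even. Thus $\chi/\chi'=\eta\nr^{s_0}$ with $\eta$ unitary, where $s_0=(p+q)/2$ is an integer and $|s_0|<e:=|p-q|/2$.

Up to a nowhere vanishing holomorphic factor, the global intertwining operator for $\GL_2$ that exchanges the two characters acts on the $\mathrm{SU}(2)$-type of dimension $2e+2k+1$ by
$$\frac{\Lambda(s,\eta)}{\Lambda(s+1,\eta)}\prod_{j=1}^k\frac{e+j-s}{e+j+s}.$$
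The completed $L$-function $\Lambda(s,\eta)$ is entire, since $p\neq q$. Its zeros lie in the open strip $0<\operatorname{Re}s<1$. So the operator is holomorphic and invertible at $s_0$.

For a set $B$ of bonds of $I$, let $w'_B$ be obtained from $w_B$ by moving $\chi'$ to the front. The intertwining operator for this move is a product of operators of the kind just considered, restricted to the subfamily induced from the segments. Its inverse is the operator for the reverse move. Both are holomorphic at $\lambda_0$.

Hence $c_{w'_B}E_B$ is given by differentiating a holomorphic invertible family. It maps $M_B$ bijectively onto the product of $[\chi']$ with the piece of $\cA(I)$ indexed by $B$. The constant term respects the filtrations by $|B|$, and we have shown that it is bijective on graded modules.
\end{proof}

For a chain $C$ of $r$ blocks of rank $d$, put
$$\iota(C)=\begin{cases}r-1&\text{if $C$ is a thin chain of characters,}\\ 1+q(d,r)-rd&\text{otherwise.}\end{cases}$$
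For a chain of characters that is not thin, this gives $\iota=1-r$. Define
$$\cost(\Phi)=\sum_C\iota(C)+\sum_{\{C,C'\}}x(C,C').$$
The parameter of a free character does not depend on $\tau$, since it is determined by the total rank of the blocks above it. Two free characters are \emph{adjacent} if their parameters differ by $1$.

\begin{proposition}\label{bound}
We have $H_k(\cA(\Phi)\otimes o)=0$ for $k<n+\cost(\Phi)$. If $\Phi$ contains two adjacent free lone characters, then this homology vanishes in all degrees.
\end{proposition}

\begin{proof}
By Lemma \ref{hull}, the hulls of the thin chains are disjoint. Form a \emph{cluster} from each thin chain together with the character $\chi'$ of that lemma, if there is one. No segment outside the clusters has its centre in any of these hulls.

Filter $\cA(\Phi)$ by the sums of the modules $\cA(\Phi;A)$ with $|A|\ge p$, where $A$ contains no bond of a thin chain. For each such $A$, order the clusters and the remaining segments of $A$ by non-increasing centre. By Lemmas \ref{coarse} and \ref{move}, the corresponding graded piece is a product $N_1\times\dots\times N_t$. Each factor is either $\cA(I)$ for a thin chain $I$, or $[T]$ for a segment $T$ of a chain that is not thin.

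We apply \eqref{additive} to this product. Inversions between distinct chains $C,C'$ contribute at least $x(C,C')$. A thin chain of length $r$ contributes at least $2r-1$, by Proposition \ref{chain}.

Let $C$ be any other chain, with $r$ blocks of rank $d$. Its sets $S_\tau(\pi)$ are $r$ disjoint consecutive translates of one set, so any two of them interlace. Hence $x(\pi,\pi')\ge[F:\QQ]\binom d2$ for distinct $\pi,\pi'\in C$. By Lemma \ref{speh}, the segments of $C$ and the inversions among them contribute at least $1+q(d,r)$. So every chain contributes at least its total rank plus $\iota(C)$, and the first assertion follows from Lemma \ref{wall}.

A free lone character takes part in no inversion in these products. Suppose that $\chi_1,\chi_2$ are two adjacent ones, with $\chi_1$ above, and that some graded piece has non-zero homology. By \eqref{sign}, the Hecke character $\chi_2\chi_1^{-1}\nr$ is trivial at infinity. It is also trivial on $\widehat\OO^\times$, and the class number is one, so it is trivial. Then $\chi_1$ and $\chi_2$ are joined by a bond, which is a contradiction.
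\end{proof}

\section{The degree count}\label{secsix}

We now prove Theorem \ref{ONE}. Put $\kappa=3,5,1$ in cases (i), (ii), (iii) respectively. By Lemma \ref{reduce} and Proposition \ref{bound}, it suffices to show that
\begin{equation}\label{goal}
\kappa\cdot\cost(\Phi)\ge n-1
\end{equation}
whenever $\Phi$ has no two adjacent free lone characters. Write $n(C)$ for the total rank of a chain $C$.

\medskip
\emph{Cases (i) and (ii).} Give each chain the amount $\iota(C)$. Then share each non-zero $x(C,C')$ between $C$ and $C'$ as follows.
\begin{itemize}
\item[(a)] If both are long chains of characters, of lengths $m$ and $m'$, give them $(4m-2)/3$ and $(4m'-2)/3$. This is possible because $x(C,C')\ge mm'$ and $(3m-4)(3m'-4)\ge4$.
\item[(b)] If only $C$ is a long chain of characters, of length $m$, then $x(C,C')=my$ for an integer $y\geq1$. Give $y$ to $C'$ and $(m-1)y$ to $C$.
\item[(c)] Otherwise give half to each.
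\end{itemize}
A lone character that is not free receives at least $1/2$. We claim that every chain other than a lone character receives at least $(n(C)+1)/\kappa$.

Let $C$ be a long chain of $m$ characters. If it is thin, it receives at least $m-1\ge(m+1)/3$. Otherwise $\iota(C)=1-m$ and $k(C)\ge2$. If (a) applies to $C$, its total is at least $(m+1)/3$. If not, its total is at least $1-m+(m-1)k(C)\ge m-1$.

Now let $C$ consist of $r$ blocks of rank $d\ge2$. In case (i) we have $b_d\ge2\lfloor d^2/4\rfloor\ge2d-2$ and $[F:\QQ]\ge2$. Hence
$$3\iota(C)-(rd+1)\ge2+2r(d-3)+3r(r-1)\binom d2.$$
The right side is positive for $d\ge3$, and it equals $(r-1)(3r-2)\geq0$ for $d=2$.

In case (ii) we have $\iota(C)=1+r^2\binom d2-rd$. For $d\ge3$ and $N=rd$, this is at least $1-N+N^2/3\ge(N+1)/5$. For $d=2$ it equals $(r-1)^2$, which is at least $(2r+1)/5$ when $r\ge2$.

There remains a lone block $\pi$ of rank two in case (ii), for which $\iota=0$. By \eqref{pure}, its two parameters have the same difference at both embeddings. If this difference were $1$, then $\pi$ would give non-zero cuspidal cohomology in $H^1(\SL_2(\OO),\CC)$. There is none for the six listed discriminants \cite{Vo}. So at each embedding some other block has a parameter between those of $\pi$. Therefore $\sum_{C'}x(C,C')\ge2$, and $C$ receives at least $1$ from (b) and (c). The claim is proved.

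Let $s$ be the number of free lone characters. They divide the other chains into $s+1$ groups, and $x(C,C')=0$ for chains in different groups. The groups lying between two consecutive free lone characters are non-empty, since no two of these characters are adjacent.

A non-empty group of total rank $N$ receives at least $(N+1)/\kappa$. This follows from the claim if the group contains a chain other than a lone character. If it does not, then $N\ge2$ because its characters are not free, and it receives at least $N/2\ge(N+1)/3$. Summing over the groups gives $\kappa\cdot\cost(\Phi)\ge(n-s)+(s-1)$, which is \eqref{goal}.

\medskip
\emph{Case (iii).} Since $F$ has a real place, every algebraic Hecke character of $F$ is a power of $\nr$ times a character of finite order. The narrow class number is one, so any two characters of $\Phi$ differ by a power of $\nr$. Hence $x(I,I')=0$ for chains of characters $I,I'$, and adjacent free characters lie in the same chain.

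This time give the whole of $x(I,C)$ to the chain of characters $I$. If $I$ has length $m$ and is not free, it receives $\iota(I)+mk(I)\ge m$. If it is free, it receives $m-1$. For a chain $C$ of blocks of rank $d\ge2$, we have $b_d\ge4\lfloor d^2/4\rfloor\ge2d$, and so $\iota(C)\ge n(C)+1$.

Let $s$ be the number of free chains of characters, and let them divide the other chains into groups. At least $s-1$ groups are non-empty. Every non-empty group contains a block of rank at least two, since a character that is not free has $x>0$ with such a block. Thus $\cost(\Phi)\ge n-s+(s-1)$. This completes the proof of Theorem \ref{ONE}.\qed

\section{The field $\QQ(\sqrt{29})$ and the remaining rings}\label{secseven}

\begin{proof}[Proof of Proposition \ref{THREE}]
The ring of integers of $F=\QQ(\sqrt{29})$ is Euclidean. Tate's elliptic curve $y^2+xy+\varepsilon^2y=x^3$, with $\varepsilon=(5+\sqrt{29})/2$, has good reduction everywhere \cite[\S5.10]{Se}. It is modular \cite{FLS}. So there is an unramified unitary cuspidal representation $\pi$ of $\GL_2(\Ad)$ whose two archimedean components are the discrete series of weight two.

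Choose a Hecke character $\omega$ of finite order with $\omega_\infty\circ\det=o$, and let $\psi$ be its restriction to $\widehat\OO^\times$. Let $\Phi$ consist of $i+1$ twists of $\omega$ and $i$ twists of $\pi\otimes\omega$ by powers of $\nr$. Arrange them alternately, so that they fill consecutive parameters with ranks $1,2,1,2,\dots,1$.

There are no bonds and no inversions. Thus $\cA(\Phi)=M_\emptyset$, and \eqref{shapiro} computes its homology. Each character has homology in degree $1$, and each block of rank two has homology in degree $3$. Hence $H_{4i+1}(\cA(\Phi)\otimes o)\ne0$, and $4i+1=n+i$. By Lemma \ref{reduce}, $H^q(\SL_n(\OO),\QQ)\ne0$ for some $q\ge\nu_n-i$. Theorem \ref{ONE}(i) excludes $q>\nu_n-i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TWO}]
If the class number is $h>1$, then $\dim H^{\nu_n}(\SL_n(\OO),\QQ)\ge(h-1)^{n-1}$ for all $n\geq2$ \cite[Theorem D]{CFP19}. For the three excluded fields, $H^{\nu_n}(\SL_n(\OO),\QQ)\ne0$ for all even $n$ \cite{MPWY}. So (i) implies (ii).

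Conversely, assume (ii). If $u\ge1$, apply Theorem \ref{ONE}(i). If $F$ is imaginary quadratic, then by the Baker--Heegner--Stark theorem it is one of the six fields of Theorem \ref{ONE}(ii). The only field left is $\QQ$, for which (i) is the theorem of Deng \cite{Deng}. This is the only place where that theorem is used.
\end{proof}

\end{document}
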